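\documentclass[pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Glauber dynamics of the Sherrington--Kirkpatrick spin-glass model: validity of the cavity theory at all times $t\ll N^{2/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dynamical cavity theory of the equilibrium Glauber dynamics of the Sherrington--Kirkpatrick model was derived for $N\to\infty$ at fixed time. We prove that it describes a system of $N$ spins at all times $t\ll N^{2/3}$, uniformly for $T\ge T_c$. In this range the spin autocorrelation measured in one run on one sample differs from the cavity prediction by $o(t^{-1/2})$, with probability tending to one. In particular, at $T_c$ it equals $[A+o(1)]t^{-1/2}$ throughout $1\ll t\ll N^{2/3}$, \textit{i.e.} up to the scale on which the finite system equilibrates. The proof combines variational bounds, built from polynomials indexed by trees, with a comparison of spin trajectories for planted and for independent couplings.
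\end{abstract}

\maketitle

\section{Introduction}
The Sherrington--Kirkpatrick (SK) model \cite{SK} is the usual testing ground for theories of spin-glass dynamics. These theories take the limit $N\to\infty$ first and examine long times afterwards. They predict a relaxation time that grows as $(T-T_c)^{-2}$ and a $t^{-1/2}$ decay of spin correlations at $T_c$ \cite{KS,SZ}. Mean-field limits on fixed time intervals have been proved for soft spins \cite{BAG}, for Ising spins with asymmetric couplings \cite{Grunwald}, and for Ising spins updated by systematic scan \cite{DGPZ}.

For equilibrium Glauber dynamics, Szamel \cite{Szamel} recently obtained a closed single-spin process by a nonrigorous cavity argument. He found the critical decay $At^{-1/2}$ and, by solving the process numerically, $A=0.964\pm0.007$. This theory also refers to fixed $t$. In a finite system the critical decay is cut off at $t\sim N^{2/3}$, as observed by Billoire and Campbell \cite{BC}, and in Ref.~\cite{Szamel} the two regimes were joined by an assumed scaling form.

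The scale $N^{2/3}$ itself is treated in recent preprints by OpenAI. They show that the mixing time at $T_c$ is $N^{2/3+o(1)}$ \cite{OAmix}, and that at times of order $N^{2/3}$ the rescaled autocorrelation converges to a function that varies from sample to sample \cite{OAfun}. These theorems do not cover $1\ll t\ll N^{2/3}$, where the power law should be seen, and we know of no other result that does. The usual error bounds for mean-field limits grow at least exponentially with $t$, and so reach at most logarithmic times.

Here we prove that the cavity theory holds in this entire range. We first work with planted couplings, as in Ref.~\cite{EMS}, and expand observables in Hermite polynomials indexed by graphs. The dominance of trees in such expansions is familiar from the analysis of algorithms \cite{MW,JP}. We construct the generator of the dynamics on trees and use it to produce trial objects for two variational principles of the finite system, in the spirit of the corrector method \cite{KV}. Variational errors are not amplified by the evolution, and we show that they are controlled by $t^{3/2}/N$. Finally, we remove the planting. This last step is the only one that uses earlier results on the SK model, all of them static \cite{Tal1,Tal2,DH}.

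\section{Model and main result}
We consider spins $\sigma_i=\pm1$ with $H=-\sum_{i<j}J_{ij}\sigma_i\sigma_j$. The $J_{ij}$ are independent Gaussians of mean $0$ and variance $1/N$, so that $T_c=1$. Every spin undergoes heat-bath updates at rate 1, and $\sigma(0)$ is drawn from the Gibbs distribution at $\beta=1/T$. We denote by $\PP$ the joint law of the couplings and the trajectory. The quantity of interest is the autocorrelation in a single run,
\begin{equation}
q_N(t)=\frac1N\sum_i\sigma_i(t)\sigma_i(0).
\end{equation}

In the theory of Ref.~\cite{Szamel}, one spin starts from a fair value and undergoes heat-bath updates at rate 1 in the field
\begin{equation}\label{eq:cav1}
h(t)=\phi(t)+\beta\Big[\sigma(t^-)-\sum_{0<t_n<t}\Delta\sigma_n\,C(t-t_n)\Big].
\end{equation}
Here $\Delta\sigma_n$ is the jump of the spin at time $t_n$ and $\phi$ is an independent centered Gaussian process. The self-consistency conditions are
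\begin{equation}\label{eq:cav2}
\E[\phi(t)\phi(s)]=C(|t-s|),\qquad \E[\sigma(t)\sigma(0)]=C(t).
\end{equation}

We will prove the following. \emph{Equations (\ref{eq:cav1}--\ref{eq:cav2}) have a unique solution $C_\beta$. For any sequences $0<\beta_N\le1$ and $t_N=o(N^{2/3})$,}
\begin{equation}\label{eq:main}
\sqrt{t_N}\,\big[q_N(t_N)-C_{\beta_N}(t_N)\big]\to0\quad\text{in $\PP$-probability.}
\end{equation}
\emph{There is a constant $0<A<\infty$, given by Eq.~\eqref{eq:A}, such that if in addition $t_N\to\infty$ and $(1-\beta_N)^2t_N/(\pi A^2)\to x<\infty$, then}
\begin{equation}\label{eq:main2}
\sqrt{t_N}\,q_N(t_N)\to A\big[e^{-x}-\sqrt{\pi x}\,\mathrm{erfc}\sqrt x\,\big]\quad\text{in $\PP$-probability.}
\end{equation}
\emph{Both statements remain true if $q_N$ is averaged over time origins in an interval of length $O(N^{2/3})$.}

At $T_c$ the limit in Eq.~\eqref{eq:main2} is $A$. Below, $N$ is large, $\lesssim$ and $O(\cdot)$ involve only absolute constants, and $\gamma>0$ is a small absolute constant whose value may change. Scalar products are written $(\cdot,\cdot)$.

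\section{Planted couplings}
Under the planted law $\PP_0$, the configuration $\sigma(0)$ is uniform and the mean of $J_{ij}$ is shifted to $\beta\sigma_i(0)\sigma_j(0)/N$. Given $J$, $\sigma(0)$ is again a Gibbs sample, so the process is stationary. The variables $X_{ij}=\sqrt N J_{ij}\sigma_i\sigma_j$ are independent Gaussians of variance 1 and mean $b=\beta/\sqrt N$.

Let $I=\{1\}$ or $\{1,2\}$; we call its elements roots. The generator maps $F(X)\prod_{i\in I}\sigma_i$ to $-(\cL_IF)(X)\prod_{i\in I}\sigma_i$, where
\begin{equation}\label{eq:Qk}
\cL_I=\sum_kQ_k,\qquad Q_kF=w(x_k)\big[F(X)\pm F(X^k)\big].
\end{equation}
Here $w(x)=1/(1+e^{2\beta x})$, $x_k=N^{-1/2}\sum_{j\ne k}X_{kj}$, and $X^k$ has the signs of all $X_{kj}$ reversed. The upper sign applies when $k$ is a root. By detailed balance each $Q_k$ is an orthogonal projection. We have
\begin{equation}\label{eq:moments}
\E_0\,q_N(t)=(1,e^{-t\cL_{\{1\}}}1),\qquad
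\E_0\,q_N(t)^2=\frac1N+\frac{N-1}N\,(1,e^{-t\cL_{\{1,2\}}}1),
\end{equation}
so both moments are nonincreasing in $t$. The Dirichlet and Thomson principles read
\begin{align}
(1,(\lambda+\cL_I)^{-1}1)&=\max_F\Big\{2(1,F)-\lambda\|F\|^2-\sum_k\|Q_kF\|^2\Big\}\label{eq:Dir}\\
&=\min_{\Xi_k\in\Ran Q_k}\Big\{\sum_k\|\Xi_k\|^2+\lambda^{-1}\Big\|1-\sum_k\Xi_k\Big\|^2\Big\}.\label{eq:Tho}
\end{align}
We will bound the first moment from below with Eq.~\eqref{eq:Dir} and the second from above with Eq.~\eqref{eq:Tho}.

We represent $F$ by its generating function $F[s]=\E_0F(X+s)$. Products of Hermite polynomials in $g=X-b$ become monomials $s^G$, indexed by multigraphs $G$. They are orthogonal, and $\|s^G\|^2$ is the product of the factorials of the edge multiplicities. With $a_k=N^{-1/2}\sum_j\partial/\partial s_{kj}$ and $a_k^\dagger=N^{-1/2}\sum_js_{kj}$ we have $x_k=a_k+a_k^\dagger+\beta-\beta/N$ and
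\begin{equation}\label{eq:Qa}
Q_k=\tfrac12\Big[1-\tanh\beta x_k+\sech(\beta x_k)\,e^{\beta(a_k-a_k^\dagger)}\,\Pi_k\Big],\qquad \Pi_k=\pm(-1)^{\deg k}.
\end{equation}
By Eq.~\eqref{eq:Qk}, $F\in\Ran Q_k$ if and only if $e^{\beta x_k}F$ is even (for a root) or odd (otherwise) in the variables $X_{kj}$. After a Gaussian shift, this says that $e^{\beta a_k^\dagger}F[s]$ has the same parity in the $s_{kj}$.

\section{Generator on trees and self-consistency}
Let $\cH$ be the space of functions of finite unlabeled rooted trees, with $\|\psi\|^2=\sum_T\psi(T)^2/|\mathrm{Aut}\,T|$. We denote by $\Omega$ the indicator of the one-vertex tree and by $S$ the isometry that adds a new root above the old one. Starting at the root, descend to the first vertex that does not have exactly one child. We call the subtree at this vertex the \emph{crown} and the vertices above it the \emph{stem}. The numbers of vertices in the tree and in its crown are $V$ and $U\ge1$.

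A tree is a multiset of branches, which are themselves trees. Hence $\cH$ is the bosonic Fock space over $\cH$, with vacuum $\Omega$. A vector is thus also a function $F(X)$ of a Gaussian field on $\cH$ with unit covariance and mean $\beta\Omega$. Its generating function is $F[s]=\E F(X+s)$, $s\in\cH$; for example, $(S\psi)[s]=(\psi,s)$. Let $a^\dagger$ be multiplication by $(\Omega,s)$. Then $(a^\dagger\psi)(T)$ is the sum of $\psi(T-j)$ over the leaves $j$ attached to the root, and $(a\psi)(T)=\psi(T+\text{leaf})$. We put $x=X(\Omega)=a+a^\dagger+\beta$ and
\begin{equation}
QF=w(x)\big[F(X)+F(-X)\big].
\end{equation}
This projection has the form \eqref{eq:Qa}, with $\Pi$ the parity of the number of branches. As before,
\begin{equation}\label{eq:Ran}
\Theta\in\Ran Q\iff e^{\beta(\Omega,s)}\Theta[s]\ \text{is even},\qquad\text{and}\qquad QS\psi=-\beta(\Omega,\psi)\,Q\Omega .
\end{equation}

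Next, consider functions $\Xi(T,v)$ of trees with a marked vertex, normed in the same way with automorphisms that fix $v$. On them $a$, $a^\dagger$ and $Q$ act through the subtree at $v$. We call $\Xi$ a \emph{flow} if $Q\Xi=\Xi$, and we set
\begin{equation}
(m\psi)(T,v)=\psi(T),\qquad(\dv\Xi)(T)=\sum_{v\in T}\Xi(T,v),\qquad \cE(\psi)=\|Qm\psi\|^2 .
\end{equation}
If the part of the tree outside the subtree at $v$ is held fixed, $\psi\mapsto m\psi$ is a bounded map into $\cH$. Therefore $\cE$ is a sum of bounded nonnegative forms and is closed on the set where it is finite. This set contains all finitely supported $\psi$. The associated self-adjoint operator is $\cL=\dv Qm$. Separating the root from the other marks gives
\begin{equation}\label{eq:rec}
\cL=Q+\cB,
\end{equation}
where $\cB$ is the sum of copies of $\cL$ acting on the branches. We define
\begin{equation}
C(t)=(\Omega,e^{-t\cL}\Omega)=\int e^{-\nu t}\mu(d\nu).
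\end{equation}

Equation \eqref{eq:rec} is the self-consistency condition. To see this, couple a heat-bath spin to the field $h=Y(\Omega)$, where $Y$ is an Ornstein--Uhlenbeck field on $\cH$ with drift $-\cL(Y-\beta\sigma\Omega)$ and noise covariance $2\cL$. Take $Y-\beta\sigma\Omega$ to be standard Gaussian at $t=0$. Solving the linear equation for $Y$ gives Eq.~\eqref{eq:cav1}, with $\phi$ of covariance $C$. On functions $\sigma F(\sigma Y)$ the evolution between updates is $e^{-t\cB}$ and an update acts as $1-Q$. The spin autocorrelation is therefore $(\Omega,e^{-t(Q+\cB)}\Omega)=C(t)$.

The solution is unique. Given the update times $t_j$, the log-probability of a spin history has bounded first and second derivatives in the fields $h(t_j)$. Gaussian interpolation between two solutions then gives
\[
|C-C'|(t)\lesssim\E\sum_{t_j<t_k\le t}|C-C'|(t_k-t_j)\le t\int_0^t|C-C'|,
\]
and Gronwall's lemma gives $C=C'$.

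\section{Critical dynamics}
In this section we allow $0<\beta\le2$. Values slightly above 1 will serve as a technical device. Let $\hat C(\lambda)$ be the Laplace transform of $C$ and let $y=\lambda\hat C$, which increases with $\lambda$. Write $\Theta_{\ge2}$ for the part of $\Theta$ with at least two branches, and define
\begin{equation}\label{eq:K}
K_\beta(\lambda)=\min\Big\{\|\Theta\|^2+(\Theta_{\ge2},(\lambda+\cB)^{-1}\Theta_{\ge2}):\ \Theta\in\Ran Q,\ (\Omega,\Theta)=1\Big\}\ge1 .
\end{equation}
By Eq.~\eqref{eq:rec}, $\hat C$ is the minimum of $\|\Theta\|^2+(\Omega-\Theta,(\lambda+\cB)^{-1}(\Omega-\Theta))$ over $\Ran Q$. By Eq.~\eqref{eq:Ran}, $\Theta=c(\Omega-\beta S\Omega)+\Theta_{\ge2}$ for some $c$. Hence $\hat C=\min_c[c^2(K+\beta^2\hat C)+(1-c)^2/\lambda]$, that is,
\begin{equation}\label{eq:y}
\frac{y}{1-y}-\beta^2y=\lambda K .
\end{equation}
The response function $g$ of Ref.~\cite{Szamel} is given by $\beta/\hat g=1+\beta^2+\lambda K$.

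The minimizer in Eq.~\eqref{eq:K} satisfies $\Theta+Q(\lambda+\cB)^{-1}\Theta_{\ge2}=KQ\Omega$. This yields a second formula,
\begin{equation}\label{eq:Kp}
1/K=\min_{\chi=\chi_{\ge2}}\big\{\cE(\Omega+\chi)+\lambda\|\chi\|^2\big\}.
\end{equation}
Indeed, $\chi=-K^{-1}(\lambda+\cB)^{-1}\Theta_{\ge2}$ attains $1/K$. The Cauchy--Schwarz inequality applied to $1=(\Theta,Q(\Omega+\chi))-(\Theta_{\ge2},\chi)$ shows that no $\chi$ does better.

\emph{Changing the temperature.} Let $D_\epsilon=e^{-\epsilon(V-1)}$. This operator commutes with $\dv$, and by Eq.~\eqref{eq:Ran} it maps flows at $\beta e^\epsilon$ to flows at $\beta$. By duality, $\cE_{\beta e^\epsilon}(D_\epsilon\psi)\le\cE_\beta(\psi)$. Thus a small change of temperature can be traded for an exponential cutoff on tree sizes. It also follows that
\begin{equation}\label{eq:Hol}
0\le K_\beta(\lambda)^{-1/2}-K_{\beta e^\epsilon}(\lambda)^{-1/2}\lesssim\sqrt{\epsilon(1+1/\lambda)} .
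\end{equation}
The first inequality is immediate from Eq.~\eqref{eq:Kp}. For the second, let $\psi=\Omega+\chi$ be optimal at $\beta e^\epsilon$, so that $\|\psi\|^2\le1+1/\lambda$. Then $D_\epsilon\psi$ does at least as well at $\beta e^{2\epsilon}$. Equation \eqref{eq:Qa} gives $\|\partial_\beta Q\,\Xi\|\lesssim\|(a^\dagger a+1)^{1/2}\Xi\|$, and $a^\dagger a+1$ summed over the marks is at most $2V$. Returning to $\beta$ therefore changes $\cE^{1/2}$ by $O(\epsilon\|V^{1/2}D_\epsilon\psi\|)=O(\sqrt\epsilon\,\|\psi\|)$.

\emph{No plateau at $T_c$.} Take $\beta=1$, let $\psi_0$ be the projection of $\Omega$ on $\ker\cL$, and put $q=\|\psi_0\|^2=y(0^+)$. By Eq.~\eqref{eq:rec}, $\ker\cL$ consists of the odd functions of the field $X$ restricted to $\ker\cL$. The projection of the constant 1 on these functions is $\tanh X(\psi_0)$. With $\xi$ a centered Gaussian of variance $q$, we get
\[
q=\E\tanh(q+\xi)=1-e^{-q/2}\,\E\sech\xi\le1-e^{-q},
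\]
because $\E\sech\xi\ge1/\E\cosh\xi$. Hence $q=0$.

\emph{Boundedness of $K$.} We use in Eq.~\eqref{eq:K} the trial vector
\begin{equation}
\Theta^\circ[s]=\vartheta\big(\beta(\Omega,s)\big),\qquad\vartheta(u)=e^{-u}(1-u^2/2)=1-u+\vartheta_3(u),\qquad\vartheta_3(u)=O(u^3).
\end{equation}
Its cost is $K^\circ(\lambda)\lesssim1+\int e^{-\lambda t}C(t)^3dt$. We claim that
\begin{equation}\label{eq:apriori}
y(\lambda)\lesssim\sqrt\lambda,\qquad K\le K^\circ\lesssim1\qquad\text{whenever }\ln\beta\le\sqrt\lambda .
\end{equation}
For $\lambda\ge1$ this is trivial. For smaller $\lambda$ in the stated range, Eq.~\eqref{eq:y} gives $y^2\le\lambda K+(\beta^2-1)y$ and so $y^2\lesssim\lambda K$. Put $y_j=y(4^{-j})$ and $\Sigma_n=1+\sum_{j=0}^n4^jy_j^3$. Since $C(t)\le y(1/t)$, we have $K^\circ(\lambda)\lesssim\Sigma_n$ for $\lambda\ge4^{-n-1}$. Hence $4^ny_n^2\le c_1\Sigma_n$ with an absolute constant $c_1$, and
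\begin{equation}\label{eq:boot}
(1-c_1y_n)\Sigma_n\le\Sigma_{n-1}.
\end{equation}
By Eqs.~\eqref{eq:y} and \eqref{eq:Hol}, $y$ is continuous and increasing in $\beta$. Since $q=0$, there are $n_0$ and $\beta_0>1$ such that $c_1y_n\le1/2$ for $n\ge n_0$ and $\beta\le\beta_0$. Then $\Sigma_n\lesssim2^n$, so $y_n\lesssim2^{-n/2}$ is summable, and Eq.~\eqref{eq:boot} gives $\Sigma_n\lesssim1$. For $\beta>\beta_0$ the allowed $\lambda$ are bounded below. This proves Eq.~\eqref{eq:apriori}.

The function $K$ decreases with $\lambda$ and increases continuously with $\beta$. It therefore has a finite limit $K_*=K_1(0^+)$ as $\lambda\downarrow0$ and $\beta\uparrow1$ along any path. We define
\begin{equation}\label{eq:A}
A=\sqrt{K_*/\pi}.
\end{equation}
In the notation of Ref.~\cite{Szamel}, $K_*=2\tau_g(T_c)$. Let $t\to\infty$ with $\beta\le1$ and $(1-\beta)^2t/K_*\to x$. By Eq.~\eqref{eq:y}, the Laplace transform of $u\mapsto\sqrt t\,C(ut)$ tends to $\sqrt{K_*}/(\sqrt{\lambda+x}+\sqrt x)$. These functions of $u$ are monotone, so they converge pointwise to the inverse transform, which at $u=1$ is the right side of Eq.~\eqref{eq:main2}. Thus Eq.~\eqref{eq:main2} follows from Eq.~\eqref{eq:main}.

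\section{Trial functions and flows of controlled size}
From now on $\beta\le1$. We fix a Laplace variable $z$ and set
\begin{gather}
\epsilon=N^{-1/20},\qquad N^{-2/3}\le z\le\epsilon^2,\qquad L=z^{-1/2},\qquad\varrho=L^3/N\le1,\\
f(n)=L^{1/2}n^{3/2}(1+n/L),\qquad W=V+f(U),\qquad
\Delta(\lambda)=\lambda^{-1/2}\big[N^{-\gamma}+\varrho^{1/2}(z/\lambda)^{1/4}\big].\nonumber
\end{gather}
The weight $W$ will measure the finite-size error. Let $\|\cdot\|_W=\|(1+\kappa W)^{1/2}\,\cdot\,\|$ with $\kappa=c_0/(Nz)$, where $c_0$ is a large absolute constant. For each $\lambda\ge z$ we construct a vector $\psi$ and a flow $\Xi$ such that
\begin{gather}
2(\Omega,\psi)-\lambda\|\psi\|^2-\cE(\psi)\ge\hat C(\lambda)-O(\Delta),\qquad
\cE(\psi)\lesssim\lambda^{-1/2},\qquad\|V^{1/2}U\psi\|^2\lesssim\lambda^{-2}+\epsilon^{-4}\lambda^{-1},\label{eq:trialP}\\
\|\Xi\|_W^2+\lambda^{-1}\|\Omega-\dv\Xi\|_W^2\le\hat C(\lambda)+O(\Delta).\label{eq:trialD}
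\end{gather}
Both consist of long stems carrying small crowns. We write $\lambda_1=\epsilon^{1/2}$, $\bar\lambda=\max(\lambda,\lambda_1)$ and $\beta_\pm=\beta e^{\pm\epsilon}$.

\emph{The crown flow.} We first find a flow $\Xi^0$ and a remainder $e=e_{\ge2}$ with
\begin{gather}
\dv\Xi^0=\Omega-\beta S\Omega+e,\qquad\|\Xi^0\|^2+\|e\|^2/\lambda\le K':=K_{\beta_+}(\bar\lambda)+N^{-\gamma},\label{eq:crown}\\
\|f(V)^{1/2}\Xi^0\|^2+\|f(V)^{1/2}e\|^2/\lambda\lesssim L^{1/2}(\epsilon^{-3/2}+\lambda^{-1/4}).\label{eq:crownw}
\end{gather}
The only one-branch component of $\Xi^0$ will be $-\beta S\Omega$, marked at the root. We will use
\begin{equation}\label{eq:fexp}
f(V)\lesssim L^{1/2}\,\epsilon'^{-3/2}e^{2\epsilon'(V-1)}\qquad\text{for }1/(2L)\le\epsilon'\le1 .
\end{equation}

For $\lambda\ge\lambda_1$, take the minimizer $\chi$ of Eq.~\eqref{eq:Kp} at $\beta_+$. The flow $KQm(\Omega+\chi)$ has divergence $\Omega-\beta_+S\Omega-\lambda K\chi$ and cost $K$. Applying $D_\epsilon$ gives Eqs.~(\ref{eq:crown}--\ref{eq:crownw}).

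For $\lambda<\lambda_1$ we again start at $\beta_+$, with the minimizer $\Theta$ of Eq.~\eqref{eq:K} at $\lambda_1$. Put $\zeta=\epsilon^{1/4}$ and call a branch slow or fast according to whether $\cL<\zeta$ or $\cL\ge\zeta$ on it. Let $p$ be the slow part of $\Omega$, so that $\|p\|^2\le2y(\zeta)\lesssim\sqrt\zeta$. Let $P$ project on vectors all of whose branches are fast, and put $\Theta'=P(\Theta-\Theta^\circ)$, which has at least two branches. By Eq.~\eqref{eq:Ran}, the vector with generating function
\begin{equation}\label{eq:tilde}
\tilde\Theta=\Theta^\circ+e^{-\beta_+(p,s)}\Theta'=P\Theta+(1-P)\Theta^\circ+\big(e^{-\beta_+(p,s)}-1\big)\Theta'
\end{equation}
belongs to $\Ran Q$. It has the form $\Omega-\beta_+S\Omega+\vartheta_3(\beta_+(p,s))+u$, where every term of $u=u_{\ge2}$ has a fast branch.

We estimate $\|\tilde\Theta\|$ and $\|\cB^{-1/2}u\|$ from the three terms on the right of Eq.~\eqref{eq:tilde}.
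\begin{enumerate}
\item When a fast branch is present, $\cB^{-1}\le(1+\lambda_1/\zeta)(\lambda_1+\cB)^{-1}$. The first term thus contributes at most $(1+\lambda_1/\zeta)K_{\beta_+}(\lambda_1)$ to the sum of the two squared norms.
\item The second term has squared norm $O(\|p\|^2)$. Its part in $u$ has a slow branch, a fast branch and at least one more. It therefore contributes $O(\|p\|^2\int e^{-\zeta t/2}C(t/2)^2dt)=O(\sqrt\zeta\,|\ln\zeta|)$ to $\|\cB^{-1/2}u\|^2$.
\item The inequality in item 1 and Eq.~\eqref{eq:apriori} give $\|\Theta'\|+\|\cB^{-1/2}\Theta'\|\lesssim1$. The third term is a tensor product of $\Theta'$ with a slow vector and contributes $O(\|p\|^2)$.
\end{enumerate}
Now mark $\tilde\Theta$ at the root and subtract the part of $Qm\cB^{-1}u$ that is marked elsewhere. That part has divergence $u$ and norm $\|\cB^{-1/2}u\|$. Applying $D_\epsilon$, we obtain a flow $\Xi'$ at $\beta$ with
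\[
\dv\Xi'=\Omega-\beta S\Omega+\vartheta_3(\beta(p_0,s)),\qquad p_0=D_\epsilon p,\qquad\|D_\epsilon^{-1}\Xi'\|^2\le K_{\beta_+}(\lambda_1)+O(\zeta^{1/5}).
\]

We remove the cubic remainder one scale at a time. Let $\zeta_j=4^{-j}\zeta$ and $\epsilon_j=\min(\epsilon,\sqrt{\zeta_j})$, and let $n$ be the first index with $\zeta_n\le\lambda$. Using the operators at $\beta e^{\epsilon_j}$, define
\[
p_j=D_{\epsilon_j}\mathbf 1_{\cL<\zeta_j}\Omega,\qquad\Xi_j=D_{\epsilon_j}Qm\,\cL^{-1}\mathbf 1_{\cL\ge\zeta_j}\Omega .
\]
Then $\Xi_j$ is a flow at $\beta$ with $\dv\Xi_j=\Omega-p_j$. By Eq.~\eqref{eq:apriori}, $\|D_{\epsilon_j}^{-1}p_j\|^2\lesssim\zeta_j^{1/2}$ and $\|D_{\epsilon_j}^{-1}\Xi_j\|^2\lesssim\zeta_j^{-1/2}$. Next,
\[
\vartheta_3(\beta(p_j,s))-\vartheta_3(\beta(p_{j+1},s))=(p_j-p_{j+1},s)\,F_j[s],\qquad
F_j[s]=\beta\int_0^1\vartheta_3'\big(\beta(vp_j+(1-v)p_{j+1},s)\big)dv .
\]
This is the divergence of the flow $(\Xi_{j+1}-\Xi_j)\otimes F_j$, in which the first factor describes the branch that contains the mark and $F_j$ describes the other branches. Since $\vartheta_3'(u)=O(u^2)$, the norm of this flow is $O(\zeta_j^{-1/4}\zeta_j^{1/2})=O(\zeta_j^{1/4})$, even after multiplication by $D_{\epsilon_{j+1}}^{-1}$.

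Subtracting these flows for $j<n$ from $\Xi'$ gives $\Xi^0$, with $e=\vartheta_3(\beta(p_n,s))$ and $\|D_{\epsilon_n}^{-1}e\|^2/\lambda\lesssim\lambda^{1/2}$. This proves Eq.~\eqref{eq:crown}. Equation \eqref{eq:crownw} follows from Eq.~\eqref{eq:fexp} and $\sum_{j\le n}\zeta_j^{1/4}\epsilon_j^{-3/4}\lesssim\epsilon^{-3/4}+\lambda^{-1/8}$.

\emph{Adding the stems.} Given any number $K\ge1$, let $y=y(K)\in(0,1)$ solve Eq.~\eqref{eq:y} and put $r=\beta(1-y)$. Then
\begin{equation}\label{eq:ids}
y(1-\beta r)=\lambda K(1-y),\qquad 1-r^2=y+(1-y)(1-\beta r).
\end{equation}
Consequently $y\le\min(1-r^2,\sqrt{\lambda K})$ and $(1-r^2)^2\ge\lambda(1-y)$. Also, $y(K)$ increases with $K$, while $y(K)/K$ decreases.

For the flow we use $K=K'$ and
\[
\Xi=(1-y)\sum_{\ell\ge0}r^\ell S^\ell\Xi^0,\qquad\Omega-\dv\Xi=\sum_{\ell\ge0}r^\ell S^\ell\big[y\Omega-(1-y)e\big].
\]
The terms of each sum are orthogonal. By Eq.~\eqref{eq:ids} the unweighted cost is at most $y(K')/\lambda$. Hence $\hat C\le y(K')/\lambda$, by Thomson's principle for $\cL$.

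On $S^\ell T$ we have $W\le\ell+2f(V(T))$, and the mean of $\ell$ with weights $r^{2\ell}$ is $r^2/(1-r^2)\le\lambda^{-1/2}$. The weight therefore adds at most a constant times
\[
\kappa\lambda^{-1/2}\big[\lambda^{-1/2}+L^{1/2}(\epsilon^{-3/2}+\lambda^{-1/4})\big]\lesssim\Delta(\lambda).
\]
Here we used $\kappa\lesssim\varrho/L$ and $\kappa L^{1/2}\lesssim N^{-1/6}$.

For the vector we use $K=K'':=K_{\beta_-}(\bar\lambda)$, and we let $\chi$ be $D_\epsilon$ applied to the corresponding minimizer of Eq.~\eqref{eq:Kp}. At $\beta$ we then have $\cE(\Omega+\chi)+\lambda\|\chi\|^2\le1/K''$ and $\|V^{3/2}\chi\|^2\lesssim\epsilon^{-4}$. Put
\[
\psi=\frac y\lambda\sum_{\ell\ge0}r^\ell S^\ell\big[\Omega+(1-\beta r)\chi\big].
\]
Equations \eqref{eq:Ran} and \eqref{eq:rec} give $\cE(\psi)=(y/\lambda)^2(1-\beta r)^2\cE(\Omega+\chi)+r^2\cE(\psi)$. By Eq.~\eqref{eq:ids}, $\cE(\psi)+\lambda\|\psi\|^2\le y/\lambda=(\Omega,\psi)$. The functional in Eq.~\eqref{eq:trialP} is thus at least $y(K'')/\lambda$, and it is at most $\hat C$. Moreover,
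\[
\|V^{1/2}U\psi\|^2\le(1-r^2)^{-2}\big[(y/\lambda)^2+K''^2(1-y)^2\|V^{3/2}\chi\|^2\big]\lesssim\lambda^{-2}+\epsilon^{-4}\lambda^{-1}.
\]
Finally, Eqs.~\eqref{eq:Hol} and \eqref{eq:apriori} give $K'/K''\le1+O(N^{-\gamma})$. The two values $y(K'')/\lambda\le\hat C\le y(K')/\lambda$ therefore differ by $O(N^{-\gamma}\lambda^{-1/2})$. This completes the proof of Eqs.~(\ref{eq:trialP}--\ref{eq:trialD}).

\section{Finite-size errors}
We transfer the trial objects to the finite system by
\begin{equation}
\iota\psi=\sum_GN^{-|G|/2}\psi(G)s^G,\qquad\iota_k\Xi=\sum_{G\ni k}N^{-|G|/2}\Xi(G,k)s^G .
\end{equation}
Here $G$ runs over forests on subsets of the sites, with one tree for each root, and $|G|$ is the number of edges. For two roots, $V$ and $U$ are summed over both trees. A given shape has $\pi_VN^{|G|}/|\mathrm{Aut}|$ labeled copies, where $\pi_V\le1$ and $\pi_V\lesssim e^{-V^2/4N}$. Thus $\|\iota\psi\|\le\|\psi\|$ and $\sum_k\|\iota_k\Xi\|^2\le\|\Xi\|^2$. In sums over labeled forests we may also drop a factor $V^2/N$.

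The errors are sums of monomials, and one monomial may have several origins. By Cauchy--Schwarz, the squared norm of such a sum is $\lesssim\sum_o n_o\|\text{term }o\|^2$, provided that $\sum1/n_o\lesssim1$ over the origins of each monomial. In particular, $n_o$ may be the number of origins.

\emph{Trial functions, one root.} We show that
\begin{equation}\label{eq:errP}
\Big(\sum_k\|Q_k\iota\psi\|^2\Big)^{1/2}\le\cE(\psi)^{1/2}+O\big(N^{-1/2}\|V^{1/2}U\psi\|\big).
\end{equation}
The first step is that, for any marked function $\varphi$ and for $\mathcal O=a^\dagger$, $a$ or $Q$,
\begin{equation}\label{eq:inter}
\sum_k\|(\mathcal O_k\iota_k-\iota_k\mathcal O)\varphi\|^2\lesssim N^{-1}\|V^{1/2}\varphi\|^2 .
\end{equation}
For $a^\dagger$, the error adds an edge from $k$ to one of the other vertices of $G$, with amplitude $N^{-1/2}$. Given $k$, the result has at most two origins.

For $a$, removing a leaf child of $k$ gives $\iota_k(1-V/N)a\varphi$, and the correction obeys Eq.~\eqref{eq:inter}. Removing any other edge $kj$ leaves two components. The number of origins is at most the size of the component of $j$, and these sizes sum over $j$ to less than $V$.

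Duhamel's formula extends the bound to the unitary operators $e^{\xi a^\dagger-\bar\xi a}$. The extra factor is $O(|\xi|^2(1+|\xi|)^2)$, because they increase $\|V^{1/2}\varphi\|$ at most by a factor $O(1+|\xi|)$. The case of $Q$ now follows from Eq.~\eqref{eq:Qa}, from $\Pi_k\iota_k=\iota_k\Pi$, and from
\[
\tanh x=\int_0^\infty\frac{\sin ux}{\sinh(\pi u/2)}\,du,\qquad\sech x=\int_0^\infty\frac{\cos ux}{\cosh(\pi u/2)}\,du .
\]

Since $Q_k$ annihilates terms that do not contain $k$, we have $Q_k\iota\psi=Q_k\iota_km\psi$. Split $m\psi=\varphi'+\varphi''$, where $\varphi'$ retains the marks at stem vertices whose child is not a leaf. By Eq.~\eqref{eq:Ran}, $Q\varphi'=0$. At most $2U$ marks remain in $\varphi''$, so Eq.~\eqref{eq:inter} bounds its contribution by the right side of Eq.~\eqref{eq:errP}.

For $\varphi'$ we use Eq.~\eqref{eq:Qk} and $w\le1$. The bracket in Eq.~\eqref{eq:Qk} replaces the product $gg'$ of the two edge variables at $k$ by $-2b(g+g')-4b^2$. If $k$ is the root, it replaces the single $g$ by $-2b$. Given $k$ and the resulting monomial, a deleted parent edge can be restored in only one way. A deleted child edge can be restored to any vertex $j$ of the detached subtree.

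At most $n+1$ choices of $j$ give $U\le n$. This is clear if the subtree has at most $n$ vertices. Otherwise fix one such choice. Every other one must lie in its crown, since rooting at an interior stem vertex makes the whole subtree a crown. Hence $\sum_jU^{-2}\lesssim1$, and we may take $n_o=U^2$. This gives $\sum_k\|Q_k\iota_k\varphi'\|^2\lesssim N^{-1}\|V^{1/2}U\psi\|^2$ and proves Eq.~\eqref{eq:errP}.

\emph{Flows, two roots.} Let $\Xi$ be a flow on pairs of trees, with the mark in either tree. We define
\begin{equation}\label{eq:Xik}
\Xi_k=e^{-\beta a_k^\dagger}\iota_ke^{\beta a^\dagger}\Xi
=\sum_{G\ni k}N^{-|G|/2}\Xi(G,k)\,s^G\prod_{j\in G\setminus k}e^{-bs_{kj}}\prod_{j\notin G}(1+bs_{kj})e^{-bs_{kj}} .
\end{equation}
The sum is finite. By Eq.~\eqref{eq:Ran}, $e^{\beta a^\dagger}\Xi$ is supported on marks with an even number of children, so $\Xi_k\in\Ran Q_k$ exactly. Write $\Xi_k=\iota_k\Xi+E_k$. We show that
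\begin{equation}\label{eq:errD}
\sum_k\|E_k\|^2+\Big\|\sum_kE_k\Big\|^2\lesssim N^{-1}\|W^{1/2}\Xi\|^2 .
\end{equation}

Define the excess $d$ of a multigraph as its number of edges minus its number of non-root vertices. The forests have $d=0$. All monomials in $E_k$ have $d\ge1$ and are therefore orthogonal to them. Relative to the squared norm of the term $(G,k)$, adding $\alpha$ edges $kj$ has weight at most $(\alpha+1)N^{-\alpha}/\alpha!$ for $j\in G$. For $j\notin G$ and $\alpha\ge2$ the weight is at most $(\alpha-1)^2N^{-\alpha}/\alpha!$. The total weight at excess $d$ is thus at most the coefficient of $u^d$ in
\[
e^{2Vu/N}/(1-2u/N).
\]

Given $k$, a multigraph $G'$ has at most $2^d$ origins. To recover $G$ we choose the parent edge of $k$, if $k$ is not a root, and one edge from $k$ to each rootless component of $G'-k$. A single vertex attached by a multiple edge may instead be omitted. A group of $n$ edges offers at most $2^{n-1}$ choices and contributes $n-1$ to $d$. Since $V\le N$, this bounds the first sum in Eq.~\eqref{eq:errD}.

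In the second sum $k$ must also be recovered. For $d\ge2$ we allow all of the at most $V+d$ vertices. The resulting factor is $O(V^3/N^2)$, which may be replaced by $O(V/N)$. For $d=1$ with a double edge, $k$ is one of its two ends, and the factor is again $O(V/N)$.

In the remaining terms one new edge $kj$ is added, with $j\in G$ and weight at most $1/N$. We need the sum of $n_o$ over $j$ to be $O(W)$.
\begin{enumerate}
\item \emph{The edge closes a cycle in one tree.} Let $v$ be the vertex of the cycle closest to the root. At most four origins have the new edge incident to $v$; for these the sum over $j$ is $O(V)$. For all other origins $v$ has at least two children in $G$, so the cycle lies in the crown. There are then at most $2U$ origins and $U$ choices of $j$, and $U^2\le f(U)$.
\item \emph{The edge joins the two trees.} It then lies on the path from 1 to 2 in $G'$. Call a vertex of this path a fork if it has a neighbor off the path. There are three cases.

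(a) If $j$ is a stem vertex, it is the first fork seen from its root. There are at most two such origins and $V$ choices of $j$.

(b) If there is no fork, both trees are paths and $j$ is the end of one of them. There is one choice of $j$, and there are at most $2V$ origins.

(c) Otherwise $j$ lies in a crown, which leaves at most $U$ choices, and one of the two trees contains a fork. Let $h$ be the distance to the new edge from the first fork of such a tree. If $h\ge1$, this fork has at least two children in $G$, so in all cases $h+1\le U$. At most four origins have a given $h$. Since $\sum_{n\ge1}n/f(n)\le\pi$, we may take $n_o=f(h+1)/(h+1)\le f(U)/U$. The sum over $j$ is at most $f(U)$.
\end{enumerate}
This proves Eq.~\eqref{eq:errD}.

\section{Mean-square deviation for planted couplings}
Let $\hat C_N$ be the Laplace transform of $\E_0q_N$. Inserting $\iota\psi$ into Eq.~\eqref{eq:Dir} and using Eqs.~\eqref{eq:trialP} and \eqref{eq:errP}, we get
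\begin{equation}\label{eq:lower}
\hat C_N(\lambda)\ge\hat C(\lambda)-O(\Delta(\lambda)),\qquad\lambda\ge z .
\end{equation}

For the second moment, regard $\dv$ as an operator $\mathsf d$ from flows to vectors, both normed by $\|\cdot\|_W$. With its maximal domain it is closed, and we restrict the space of flows to the closure of that domain. Let $\tilde\mu$ be the spectral measure of $\Omega$ for $\tilde\cL=\mathsf{dd}^*$. The function $\tilde C(\lambda)=\int\tilde\mu(d\nu)/(\lambda+\nu)$ is the minimum of the left side of Eq.~\eqref{eq:trialD}, so $\tilde C\le\hat C+O(\Delta)$ for $\lambda\ge z$. Put
\[
\Psi=(z+\tilde\cL\otimes1+1\otimes\tilde\cL)^{-1}\,\Omega\otimes\Omega,\qquad\Xi=(\mathsf d^*\otimes1)\Psi\oplus(1\otimes\mathsf d^*)\Psi .
\]
This is a flow on pairs of trees with $\Omega\otimes\Omega-\dv\Xi=z\Psi$. In the product of the weighted norms its cost is $\int\tilde C(z+\nu)\tilde\mu(d\nu)$. For $c_0$ large, the product weight absorbs the error \eqref{eq:errD} divided by $z$. Inserting Eq.~\eqref{eq:Xik} into Eq.~\eqref{eq:Tho} therefore gives
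\begin{equation}\label{eq:upper}
\int_0^\infty e^{-zt}\,\E_0q_N(t)^2dt\le\frac1{Nz}+\int\tilde C(z+\nu)\,\tilde\mu(d\nu).
\end{equation}

We now expand the square and use $\int\tilde C\,d\mu=\int\hat C\,d\tilde\mu$, with all functions evaluated at $z+\nu$:
\[
\int_0^\infty e^{-zt}\,\E_0(q_N-C)^2dt\le\frac1{Nz}+\int(\tilde C-\hat C)\,d(\tilde\mu+\mu)+2\int(\hat C-\hat C_N)\,d\mu
\lesssim\frac1{Nz}+\int\Delta\,d(\tilde\mu+\mu).
\]
Both measures have bounded total mass and give mass $O(\sqrt\lambda)$ to $[0,\lambda]$ for $\lambda\ge z$. Summing over dyadic intervals, we obtain
\begin{equation}\label{eq:ms}
\int_0^\infty e^{-zt}\,\E_0\big[q_N(t)-C(t)\big]^2dt\lesssim N^{-\gamma}+(Nz^{3/2})^{-1/2}.
\end{equation}

Let $t=t_N=o(N^{2/3})$ and $z=\min(1/t,\epsilon^2)$, so that the right side tends to zero. For any fixed small $\theta>0$ we can then find $t_-\in[(1-\theta)t,t]$ and $t_+\in[t,(1+\theta)t]$ at which $\E_0(q_N-C)^2=o(1/t)$. By Eq.~\eqref{eq:moments}, $\E_0q_N(t)^2\le\E_0q_N(t_-)^2$ and $\E_0q_N(t)\ge\E_0q_N(t_+)$. Also $|C(t_\pm)-C(t)|\lesssim\theta t^{-1/2}$, because $t|\dot C(t)|\le C(t/2)\lesssim t^{-1/2}$. Letting $N\to\infty$ and then $\theta\to0$ gives
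\begin{equation}\label{eq:pl}
t_N\,\E_0\big[q_N(t_N)-C(t_N)\big]^2\to0 .
\end{equation}
By stationarity and convexity, the same holds after averaging over time origins.

\section{From planted to independent couplings}
At $T_c$ the logarithm of the likelihood ratio of the two coupling distributions diverges \cite{DH}, so the usual contiguity argument is unavailable. We show that contiguity survives for the spins alone:
\begin{equation}\label{eq:contig}
\PP_0(\mathcal A_N)\to0\ \Longrightarrow\ \PP(\mathcal A_N)\to0
\end{equation}
for events $\mathcal A_N$ determined by the spin trajectory up to a time $t_{\max}=O(N^{2/3})$. Together with Eq.~\eqref{eq:pl}, this proves Eq.~\eqref{eq:main}.

Following Comets and Neveu \cite{CN}, we write $\beta J_{ij}=B_{ij}(\beta^2)$, where the $B_{ij}(\tau)$ are independent Brownian motions of variance $\tau/N$. Let $Z_\tau$ be the partition function for the couplings $B(\tau)$, divided by its mean. Let $\langle\cdot\rangle$ be the corresponding Gibbs average and $M_{ij}=\langle\sigma_i\sigma_j\rangle$, so that $dZ/Z=\sum_{i<j}M_{ij}dB_{ij}$. We denote replica overlaps by $R_{ab}$ and put $\eta=1-\tau$ and $\delta=(N\eta)^{-1/2}$.

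We use three known results. In the last two the coupling matrix is completed to a GOE matrix, with eigenvalues $\omega_1\ge\omega_2\ge\dots$. Its Ising and spherical partition functions, with uniform probability as the reference measure, are $\cZ_\beta$ and $\cZ_\beta^{\rm s}$.
\begin{enumerate}
\item[(i)] If $N\eta^3\to\infty$, the moments $\E\langle(R_{12}/\delta)^{2k}\rangle$ stay bounded (Ref.~\cite{Tal2}, Sec.~11.7). Hence there is $\Lambda_0\ge1$ such that $\E\langle R_{12}^6\rangle\lesssim\delta^6$ for $\eta\ge\Lambda_0N^{-1/3}$.
\item[(ii)] $\E(\cZ_1/\cZ_1^{\rm s}-1)^2\lesssim N^{-1/3}$, and both $\ln\cZ_1$ and $\ln\cZ_1^{\rm s}$ have variance $\frac16\ln N+O(1)$ \cite{DH}.
\item[(iii)] $\E\,\omega_1\ge2-O(N^{-2/3})$ \cite{LR}. By interlacing with a minor, the same holds for $\omega_2$.
\end{enumerate}

\emph{Outside the critical window.} For $\eta\ge\Lambda_0N^{-1/3}$ we have
\begin{equation}\label{eq:stat}
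\E\big\langle(\sigma^TM\sigma/N^2-\delta^2)^2\big\rangle\lesssim\delta^5/\eta,\qquad\E\Tr M^3\lesssim N/\eta^3 .
\end{equation}
To prove this, write $[\,\cdot\,]=\E\langle\cdot\rangle$ and $R_{ab}=R^-_{ab}+\varsigma_a\varsigma_b/N$, where $\varsigma_a$ is the last spin of replica $a$. We use the interpolation that switches on the couplings of the last spin (Ref.~\cite{Tal1}, Sec.~1.6). Each derivative along it inserts one factor $\tau\varsigma_a\varsigma_bR^-_{ab}$, and averages of nonnegative functions change by at most a constant factor. Let $F$ be a product of $n\le3$ overlaps $R^-$. Taylor's formula and (i) give
\[
[\varsigma_1\varsigma_2F]=\tau[R^-_{12}F]+O(\delta^{n+2})=O(\delta^{n+1}).
\]
By symmetry between the sites, one factor $R_{12}$ in a moment may be replaced by $\varsigma_1\varsigma_2$. Expanding the other factors and using $1/N\le\delta^2$, we get
\begin{align*}
[R_{12}^2]&=1/N+\tau[R_{12}^2]+O(\delta^3),\\
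[R_{12}^2R_{13}^2]&=[R_{13}^2]/N+\tau[R_{12}^2R_{13}^2]+O(\delta^5),\\
[R_{12}R_{23}R_{31}]&=\tau[R^-_{12}R^-_{23}R^-_{31}]+O(\delta^4).
\end{align*}
The first two lines give the first bound in Eq.~\eqref{eq:stat}. In the third, $N^3\langle R_{12}R_{23}R_{31}\rangle=\Tr M^3$. Passing to $R^-$ replaces the positive matrix $M$ by a principal minor, which can only decrease this trace. The second bound follows.

\emph{Inside the critical window.} For $\tau_0=1-\Lambda_0N^{-1/3}$ we have
\begin{equation}\label{eq:window}
\E\ln Z_{\tau_0}-\E\ln Z_1\lesssim1 .
\end{equation}
To see this, rescale the sphere to squared radius $N\beta$ and use polar coordinates for the two leading eigendirections. Up to a factor independent of $\beta$, the quantity $\beta^{N/2-1}e^{-N\beta\omega_2/2}\cZ^{\rm s}_\beta$ equals
\[
\int_{|v|^2\le N\beta}d^{N-2}v\;e^{\sum_{a\ge3}(\omega_a-\omega_2)v_a^2/2}\int_0^{2\pi}d\theta\;e^{(\omega_1-\omega_2)(N\beta-|v|^2)\cos^2\theta/2},
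\]
which increases with $\beta$. At $\beta=\sqrt{\tau_0}$ this gives
\[
\Big(\ln\cZ_\beta^{\rm s}-\frac{N\beta^2}4\Big)-\Big(\ln\cZ_1^{\rm s}-\frac N4\Big)\le\frac N2\Big[(1-\beta)(2-\omega_2)+O\big((1-\beta)^3\big)\Big].
\]
By (iii), the mean of the right side is bounded above. Next, $\cZ^{\rm s}_\beta$ is the average of $\cZ_\beta$ over rotations of the matrix \cite{Comets}, so $\E\ln\cZ_\beta\le\E\ln\cZ_\beta^{\rm s}$. Finally, by (ii) the ratio $\cZ_1/\cZ_1^{\rm s}$ lies outside $[1/2,2]$ with probability $O(N^{-1/3})$, and its logarithm has second moment $O(\ln N)$. Hence $\E\ln\cZ_1\ge\E\ln\cZ_1^{\rm s}-O(1)$, which proves Eq.~\eqref{eq:window}.

\emph{Interpolation.} For $\tau\le\beta^2$ define $d\PP_\tau=(Z_{\beta^2}/Z_\tau)\,d\PP$. This is the planted law at $\tau=0$ and $\PP$ at $\tau=\beta^2$. Under $\PP_\tau$ the matrix $B(\tau)$ keeps its original distribution, $\sigma(0)$ is a Gibbs sample for $B(\tau)$, and the remaining increment of $B$ is planted on $\sigma(0)$. Given $B(\tau)$, the trajectory is stationary, so every $\sigma(t)$ has the Gibbs distribution for $B(\tau)$.

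Let $\Phi(\tau,B)=\PP_\tau(\mathcal A_N\,|\,B(\tau)=B)$. Since $Z_\tau\Phi$ is a $\PP$-martingale, It\^o's formula gives
\begin{equation}
\frac d{d\tau}\PP_\tau(\mathcal A_N)=-\E\sum_{i<j}v_{ij}\frac{\partial\Phi}{\partial B_{ij}},\qquad v=(M-1)/N .
\end{equation}
The derivative of $\Phi$ in the direction $v$ is the conditional covariance of the indicator of $\mathcal A_N$ with the derivative of the log-likelihood. The latter has two parts. The initial configuration contributes $\frac12\sigma^Tv\sigma$, up to a constant. Each update of a site $k$ contributes $(v\sigma)_k(\sigma_k^{\rm new}-\tanh\beta h_k)$, where $h_k$ is the local field. These contributions form a martingale, whose variance is at most $t_{\max}\langle|v\sigma|^2\rangle\le2t_{\max}\Tr M^3/N^2$ by stationarity. Equation \eqref{eq:stat} now yields
\[
\Big|\frac d{d\tau}\PP_\tau(\mathcal A_N)\Big|\lesssim N^{-1/4}\eta^{-7/4}+(t_{\max}/N)^{1/2}\eta^{-3/2}.
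\]
Fix a large $\Lambda$ and put $\tau_\Lambda=\min(\beta^2,1-\Lambda N^{-1/3})$. Integration gives
\begin{equation}\label{eq:tv}
\PP_{\tau_\Lambda}(\mathcal A_N)\le\PP_0(\mathcal A_N)+c_2\Lambda^{-1/2},
\end{equation}
where $c_2$ depends only on the bound on $t_{\max}/N^{2/3}$.

On the remaining interval, $\ln(Z_{\beta^2}/Z_{\tau_\Lambda})=\mathcal M-\mathcal Q/2$. Here $\mathcal M$ is a martingale increment with quadratic variation $\mathcal Q=\frac12\int_{\tau_\Lambda}^{\beta^2}(N\langle R_{12}^2\rangle-1)\,d\tau$. Using Eq.~\eqref{eq:stat} below $\tau_0$ and Eq.~\eqref{eq:window} above it, we find that $\mathcal Q$ is at most $\frac12\ln\Lambda$ plus a nonnegative variable of mean $O(1)$. In particular $\E\mathcal M^2\lesssim\ln\Lambda$. By the inequalities of Markov and Chebyshev, $Z_{\beta^2}/Z_{\tau_\Lambda}\ge\Lambda^{-1/3}$ outside an event of $\PP$-probability $O(1/\ln\Lambda)$. With Eq.~\eqref{eq:tv},
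\[
\PP(\mathcal A_N)\le O(1/\ln\Lambda)+\Lambda^{1/3}\,\PP_0(\mathcal A_N)+c_2\Lambda^{-1/6}.
\]
Letting $N\to\infty$ and then $\Lambda\to\infty$ proves Eq.~\eqref{eq:contig}, and with it Eqs.~(\ref{eq:main}--\ref{eq:main2}).

\section{Discussion and outlook}
We have shown that the single-spin theory of Ref.~\cite{Szamel} describes individual runs of the finite SK model at all times $t\ll N^{2/3}$ and all $T\ge T_c$. At $T_c$, one amplitude governs the whole critical decay. We did not recompute its value, which is the constant estimated numerically in Ref.~\cite{Szamel}. The scale $N^{2/3}$ is the natural limit of a deterministic theory, since on that scale even the thermally averaged autocorrelation depends on the sample \cite{OAfun}. In our proof it arises because the relevant trees have about $t^{1/2}$ vertices. Their self-intersections have weight $t^{1/2}/N$ and act for a time $t$.

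For planted couplings we obtained convergence in mean square, with the rate \eqref{eq:ms}. For independent couplings we proved convergence in probability. This gives the average over samples at fixed $t$. At diverging $t$ it covers averages over any fixed number of samples, but it does not exclude a contribution of rare runs to the exact mean.

Several questions remain. We expect that $1/K_*$ equals the microscopic coefficient $c_*$ in the scaling limit of Ref.~\cite{OAfun}, but we have not proved it. The rate in Eq.~\eqref{eq:ms} is probably not optimal and does not identify the leading finite-size correction. Finally, our bounds rely on reversibility and stationarity, so a quench from a random configuration requires a different argument.

\end{document}
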